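\documentclass{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\hfill\rule{0.5em}{0.5em}\medskip}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\cc}{\mathbf{c}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\dd}{\mathfrak{d}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\nn}{\mathfrak{n}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Uniqueness for degenerate evolution equations of $p$-Laplace type with absorption and signed measure data}
\author{Claude}
\date{Autonomous unpublished manuscript}
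\maketitle

\begin{abstract}
For $p>2$ and a bounded domain $\Omega\subset\mathbb{R}^N$, we study the uniqueness of renormalized solutions of
\[
u_t-\dv A(x,t,\nabla u)+\mathcal{G}(u)=\mu\quad\text{in }\Omega\times(0,T),\qquad u(0)=u_0,
\]
with Dirichlet conditions. Here $\mathcal{G}$ is nondecreasing and $\mu$ is a signed measure which may charge sets of zero capacity. When $A=A(x,\xi)$ is homogeneous in $\xi$ and merely measurable in $x$, we prove uniqueness, comparison and $L^1$ contraction for every $\mu$ which is good in time and every signed measure $u_0$. For general operators we prove the same under a density condition on the singular part of $\mu$. An example shows that, for every $2<p<N$, uniqueness can fail when both homogeneity and the density condition are dropped.
\end{abstract}

\section{Introduction}

Throughout the paper $\Omega$ is a bounded domain of $\mathbb{R}^N$, $N\geq2$, $Q=\Omega\times(0,T)$ and $p>2$. Our subject is the problem
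\begin{equation}\label{abs}
\left\{\begin{array}{l}
u_t-\mathcal{A}(u)+\mathcal{G}(u)=\mu\qquad\text{in }Q,\\
u=0\qquad\text{on }\partial\Omega\times(0,T),\\
u(0)=u_0\qquad\text{in }\Omega.
\end{array}\right.
\end{equation}
The datum $\mu$ belongs to the space $\mathcal{M}_b(Q)$ of bounded signed Radon measures, and $u_0\in L^1(\Omega)$. The term $\mathcal{G}(u)=\mathcal{G}(x,t,u)$ is a Carath\'eodory function, nondecreasing in $u$ and vanishing at $u=0$. The operator is $\mathcal{A}(u)=\dv A(x,t,\nabla u)$, where $A$ is a Carath\'eodory function and, omitting $(x,t)$, $A(0)=0$ and
\begin{gather}
(A(\xi)-A(\zeta)).(\xi-\zeta)\geq\Lambda_1|\xi-\zeta|^p,\label{A1}\\
|A(\xi)-A(\zeta)|^2\leq\Lambda_2(|\xi|+|\zeta|)^{p-2}(A(\xi)-A(\zeta)).(\xi-\zeta),\label{A2}
\end{gather}
with $\Lambda_1,\Lambda_2>0$. In particular $|A(\xi)-A(\zeta)|\leq\Lambda_2(|\xi|+|\zeta|)^{p-2}|\xi-\zeta|$. We call $A$ \textit{homogeneous} if it does not depend on $t$ and
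\[
A(x,s\xi)=|s|^{p-2}s\,A(x,\xi)\qquad\forall s\in\mathbb{R}.
\]
Examples are $\Delta_pu$, $\dv(a(x)|\nabla u|^{p-2}\nabla u)$ and $\sum_i\partial_i(a_i(x)|\partial_iu|^{p-2}\partial_iu)$, with measurable coefficients lying between two positive constants.\medskip

Let us review what is known. A measure splits as $\mu=\mu_0+\mu_s$, where the \textit{diffuse} part $\mu_0$ does not charge the sets of zero parabolic $p$-capacity and the \textit{singular} part $\mu_s$ is carried by such a set. If $\mu_s=0$, existence and uniqueness of a renormalized solution were proved in \cite{DPP} for $\mathcal{G}=0$, and in \cite{PPP} with absorption. For general $\mu$ and $\mathcal{G}=0$, existence is due to Petitta \cite{Pe} and stability to Bidaut-V\'eron and Nguyen \cite{BN1}, who record that uniqueness is open.

In \cite{BN2} the same authors solved (\ref{abs}) for any $\mu$ when $\mathcal{G}$ is subcritical. For supercritical powers and exponentials they solved it for measures which are \textit{good in time}, that is $|\mu|\leq f+\omega\otimes F$ with $f,F$ integrable and $\omega\in\mathcal{M}_b^+(\Omega)$, under capacitary conditions on $\omega$. Measures as initial data are treated in \cite{BN3}. No comparison principle was available, so that ordered solutions had to be selected by approximation.

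For $p\neq2$, the published uniqueness results for singular data that we know are of a special nature. The nonnegative solution of $u_t=\Delta_pu$ issuing from a Dirac mass is unique \cite{KaVa,La}. In the elliptic case, uniqueness holds for $p=N$ \cite{GIS,DHM}, for solutions which are assumed to be comparable \cite{DMOP,Gu}, and for a Dirac mass \cite{KiVe}. The last result was recently extended in \cite{Car} to homogeneous operators with measurable coefficients, by studying the quotient of two solutions.

\section{Main results}

We first consider the problem without perturbation,
\begin{equation}\label{pmu}
u_t-\mathcal{A}(u)=\mu\ \text{ in }Q,\qquad u=0\ \text{ on }\partial\Omega\times(0,T),\qquad u(0)=u_0.
\end{equation}
Its renormalized solutions, called R-solutions, are defined in Section \ref{S3}.

\begin{theorem}\label{T1}
Let $A$ be homogeneous, $u_0\in L^1(\Omega)$ and $\mu\in\mathcal{M}_b(Q)$. Assume that
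\begin{equation}\label{time}
|\mu_s|\ll\omega\otimes\tau,
\end{equation}
where $\omega\in\mathcal{M}_b^+(\Omega)$, and $\tau\in\mathcal{M}_b^+((0,T))$ has no singular continuous part. Then (\ref{pmu}) has exactly one R-solution.
\end{theorem}

No condition is imposed on $\omega$, on $\mu_0$ or on the sign of $\mu$. Condition (\ref{time}) allows any measure which is good in time, plus arbitrary measures placed at countably many instants. For general operators we have the following.

\begin{theorem}\label{T2}
Let $u_0\in L^1(\Omega)$ and $\mu\in\mathcal{M}_b(Q)$. Assume that, for $|\mu_s|$-a.e. $(x,t)$,
\begin{equation}\label{dens}
\limsup_{r\to0}r^{-N}|\mu_s|\big(B_r(x)\times(t-r^p,t+r^p)\big)<\infty.
\end{equation}
Then (\ref{pmu}) has exactly one R-solution.
\end{theorem}

Next we add the absorption term, with no restriction on its growth.

\begin{theorem}\label{T3}
Let each of $\mu,\tilde\mu$ satisfy the assumptions of Theorem \ref{T1} or of Theorem \ref{T2}. If $u,v$ are R-solutions of (\ref{abs}) with data $(\mu,u_0)$ and $(\tilde\mu,v_0)$, then for a.e. $t$
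\[
\int_\Omega(u-v)^+(t)+\int_0^t\!\!\int_\Omega(\mathcal{G}(u)-\mathcal{G}(v))^+\leq\int_\Omega(u_0-v_0)^++(\mu-\tilde\mu)^+(Q).
\]
In particular (\ref{abs}) has at most one R-solution, and ordered data give ordered solutions.
\end{theorem}

When $u_0\in\mathcal{M}_b(\Omega)$, we understand (\ref{abs}) as the problem in $\Omega\times(-1,T)$ with initial value $0$ and right-hand side $\mu+u_0\otimes\delta_0$, where $\mathcal{G}=0$ for $t<0$.

\begin{corollary}\label{C}
(i) Let $A$ be homogeneous and $\mu$ be good in time. Then (\ref{abs}) has at most one R-solution for every signed $u_0\in\mathcal{M}_b(\Omega)$. It has exactly one if $\mathcal{G}=0$, or if $\mathcal{G}(u)=|u|^{q-1}u$ with $0<q<p-1+p/N$.

(ii) The solution of the problem with power absorption given by \cite[Theorem 2.3]{BN2} is unique if $A$ is homogeneous. The solution of the problem with exponential absorption given by \cite[Theorem 2.5]{BN2} is unique for any $A$ satisfying (\ref{A1}), (\ref{A2}).
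\end{corollary}

Homogeneity cannot be removed from Theorem \ref{T1}, nor (\ref{dens}) from Theorem \ref{T2}:

\begin{theorem}\label{T4}
Let $2<p<N$, $\Omega=B_1$ and $T>0$. There exist $A=A(x,\xi)$ satisfying (\ref{A1}), (\ref{A2}), $u_0\in L^1(\Omega)$ and $a>0$ such that (\ref{pmu}) with $\mu=a\,\delta_0\otimes dt$ has more than one R-solution.
\end{theorem}

We do not settle the case of a homogeneous operator and a completely arbitrary measure. Singular parts which satisfy neither (\ref{time}) nor (\ref{dens}), for instance those with a Cantor type dependence on time, are outside our results.\medskip

The proofs go as follows. In Section \ref{S3} we attach to two solutions a defect measure, which acts as a source for \textit{both} $(u-v)^+$ and $(u-v)^-$. In Section \ref{S4} we show that a positive defect must concentrate on intrinsic cylinders \cite{DiB}, at every large level. This uses estimates in the manner of \cite{BoGa} and an iteration inspired by \cite{KiMa}.

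In Section \ref{S5} we show that $u-v$ has asymptotically a constant sign on the slices of these cylinders, which is a contradiction. For this we compare $u$ and $v$ with a one-parameter family of exact solutions. In the absolutely continuous case the family consists of the multiples of a stationary solution, and we use quotients as test functions, an idea which goes back to \cite{DiSa}. In the atomic case it consists of the time dilations of B\'enilan and Crandall \cite{BeCr}. That family need not be strictly increasing at a given time. The key point is that it is so after integration in time, and that this is enough.

\section{Renormalized solutions and the defect measure}\label{S3}

We set $X=L^p(0,T;W_0^{1,p}(\Omega))$, $T_k(r)=\max(-k,\min(r,k))$ and $p_c=p-1+p/N$. The letters $c,C,\alpha$ denote positive constants, which may depend on the solutions under study. By \cite{DPP}, $\mu_0=f-\dv g+h_t$ with $f\in L^1(Q)$, $g\in(L^{p'}(Q))^N$ and $h\in X$. This identity holds against test functions which need not vanish at $t=0$.

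\begin{definition}[\cite{Pe,BN1}]
A function $u$ is an R-solution of (\ref{pmu}) if, for some decomposition $(f,g,h)$, the function $U=u-h$ has the following properties, where $F=A(\nabla u)-g$. It belongs to $L^\infty(0,T;L^1(\Omega))$ and to $L^s(0,T;W_0^{1,s}(\Omega))$ for $1\leq s<p-\frac{N}{N+1}$, and $T_k(U)\in X$ for all $k$. For any $S\in W^{2,\infty}(\mathbb{R})$ with $S(0)=0$ and $S'$ compactly supported,
\begin{equation}\label{ren}
S(U)_t-\dv(S'(U)F)+S''(U)F.\nabla U=S'(U)f,\qquad S(U)(0)=S(u_0).
\end{equation}
Finally, for any $\varphi\in C(\overline Q)$,
\begin{equation}\label{flux}
\lim_{m\to\infty}\frac1m\int_{\{m\leq\pm U<2m\}}\varphi A(\nabla u).\nabla U=\int_Q\varphi\,d\mu_s^\pm.
\end{equation}
An R-solution of (\ref{abs}) is a function $u$ such that $\mathcal{G}(u)\in L^1(Q)$, which is an R-solution of (\ref{pmu}) with datum $\mu-\mathcal{G}(u)$.
\end{definition}

We use the stability theorem \cite[Theorem 1.1]{BN1}, combined with \cite[Proposition 3.5]{BN2}, in the following form. It gives in particular the existence part of Theorems \ref{T1} and \ref{T2}.

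\begin{theorem}\label{sta}
Every $\pi\in\mathcal{M}_b^+(Q)$ has approximations $\pi_n\in C_c^\infty(Q)$, with $\|\pi_n\|_1\leq\pi(Q)$ and $\int\pi_n\to\pi(Q)$, which have the following property. Write $\mu^+$ and $\mu^-$ as finite sums of nonnegative measures and replace each term by its approximation. Add smooth functions tending to $\phi$ in $L^1(Q)$, and take smooth initial values tending to $u_0$ in $L^1(\Omega)$. Then a subsequence of the corresponding solutions converges a.e., together with the gradients, to an R-solution of (\ref{pmu}) with data $(\mu+\phi,u_0)$. If $\pi$ is singular, any nonnegative sequence in $C_c^\infty(Q)$ converging narrowly to $\pi$ can be used.
\end{theorem}

We say that $Z\in L^\infty(0,T;L^1(\Omega))$ is \textit{admissible}, with flux $F$ and sources $f\in L^1(Q)$, $\nu\in\mathcal{M}_b(Q)$, if $T_k(Z)\in X$ for all $k$,
\[
Z_t-\dv F=f+\nu,\qquad|F|\leq C(|\nabla Z|+b)^{p-1},\qquad\int_{\{|Z|\leq k\}}|\nabla Z|^p\leq Ck\quad(k\geq1)
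\]
for some $b\in L^p(Q)$, and $Z$ satisfies (\ref{ren}) for $S$ of class $C^2$, with some initial value in $L^1(\Omega)$. If $u$ is an R-solution, then $u-h$ is admissible with $\nu=\mu_s$, by \cite[Proposition 2.8]{BN1} and (\ref{flux}).

Let $\Z=(Z_i)$ be a finite family of admissible functions. We set $\mathbf f=(f_i)$ and $D=|\nabla\Z|+b$. Using the Gagliardo--Nirenberg inequality as in \cite{BN1}, we have for $k\geq1$
\begin{equation}\label{lev}
\int_{\{|\Z|\leq k\}}D^p\leq Ck,\qquad|\{|\Z|>k\}|\leq Ck^{-p_c},\qquad D^{p-1}\in L^1(Q).
\end{equation}
For $G$ of class $C^2$, with partial derivatives $G_i,G_{ij}$, we write
\[
\LL[G]=G(\Z)_t-\dv\sum_iG_i(\Z)F_i,\qquad\HH[G]=\sum_{i,j}G_{ij}(\Z)F_i.\nabla Z_j.
\]
If $G$ has compact support, we have the chain rule
\begin{equation}\label{chain}
\LL[G]=\sum_iG_i(\Z)f_i-\HH[G],
\end{equation}
with initial value $G(\Z(0))$. If $\nabla G(0)=0$, the test functions need not vanish on $\partial\Omega$. Indeed $G(\Z)=G((S(Z_i))_i)$ for a suitable $S$, and the functions $S(Z_i)\in X\cap L^\infty(Q)$ have time derivatives in $X'+L^1(Q)$. So (\ref{chain}) follows by regularization in time, exactly as for a single function \cite{Po,DPP}. To treat other $G$ we multiply them by $\chi_n=\chi(\Z/n)$, where $\chi$ is smooth, $0\leq\chi\leq1$, $\chi=1$ on the unit ball and $\chi=0$ outside the ball of radius $2$.\medskip

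From now on, and until the end of Section \ref{S5}, $u$ and $v$ are two R-solutions of (\ref{pmu}) with the same data, relative to decompositions $(f,g,h)$ and $(\tilde f,\tilde g,\tilde h)$. We take $b\geq|\nabla h|+|\nabla\tilde h|+(|g|+|\tilde g|)^{1/(p-1)}$ and set
\[
w=u-v,\qquad\sigma=A(\nabla u)-A(\nabla v),\qquad\DD=\sigma.\nabla w\geq\Lambda_1|\nabla w|^p.
\]

\begin{lemma}\label{def}
The function $v-h$ is admissible, with flux $A(\nabla v)-g$ and sources $f,\mu_s$. For $k\geq1$ we have $\int_{\{|w|\leq k\}}\DD\leq Ck$. There is a measure $\dd$, with $|\dd|\leq C|\mu_s|$, such that
\begin{equation}\label{defect}
\Psi(w)_t-\dv(\Psi'(w)\sigma)=-\Psi''(w)\DD+\big(\Psi'(+\infty)-\Psi'(-\infty)\big)\dd
\end{equation}
whenever $\Psi\in C^2(\mathbb{R})$, $\Psi(0)=0$ and $\Psi''$ has compact support. If $\dd\leq0$, then $u=v$.
\end{lemma}

\begin{proof}
Take $\Z=(u-h,v-\tilde h,\tilde h-h)$. The last component lies in $X$, has initial value $0$ and time derivative $f-\tilde f+\dv(\tilde g-g)$, so it is admissible. Summing (\ref{flux}) over dyadic levels we get, for $0\leq\varphi\in C(\overline Q)$,
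\begin{equation}\label{conc}
\limsup_{n\to\infty}\frac1n\int_{\{|\Z|\leq2n\}}\varphi D^p\leq C\int_Q\varphi\,d|\mu_s|.
\end{equation}
Let $(W,F)$ be either $(v-h,A(\nabla v)-g)$ or $(w,\sigma)$. In both cases it is a linear combination of the $(Z_i,F_i)$, and
\[
F.\nabla W\geq c|\nabla W|^p-Cb^p,\qquad|F|\leq C(|\nabla W|+b)D^{p-2}.
\]
We have $\HH[\Psi(W)\chi_n]=\chi_n\Psi''(W)F.\nabla W+R_n$, where
\begin{equation}\label{rem}
|R_n|\leq C\Big(\frac{|\Psi'(W)|}{n}(|\nabla W|+b)D^{p-1}+\frac{|\Psi(W)|}{n^2}D^p\Big)\one_{\{n\leq|\Z|\leq2n\}}.
\end{equation}

First take $\Psi$ even and convex, with $|\Psi'|\leq1$, $\Psi''\leq C/k$, and $\Psi''\geq1/(2k)$ on $[-k,k]$. Integrating (\ref{chain}) over $Q$ and using (\ref{lev}), we find
\[
\int_{\{|W|\leq k\}}\big(|\nabla W|^p+|F.\nabla W|\big)\leq Ck.
\]

For general $\Psi$, all the terms of (\ref{chain}) other than $R_n$ now converge as $n\to\infty$. Hence $-R_n$ converges to a measure, which is linear in $\Psi$ and is dominated by $C\|\Psi'\|_\infty|\mu_s|$, by (\ref{conc}). If $\Psi'$ has compact support, (\ref{rem}) and H\"older's inequality give $\|R_n\|_1\leq Cn^{-1/p}$, and $\Psi(W)\chi_n\to\Psi(W)$ in $X$. This proves that $v-h$ is admissible. It also proves that the limit measure depends only on $\Psi'(\pm\infty)$. For $W=w$ the limit vanishes when $\Psi(r)=r$, because $w_t=\dv\sigma$. This gives (\ref{defect}).

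Finally let $\dd\leq0$, and let $\Psi$ be even, convex and positive outside $0$. Since $w(0)=0$, integration of (\ref{defect}) gives $\int_\Omega\Psi(w(t))\leq0$ for a.e. $t$.
\end{proof}

\section{Concentration on intrinsic cylinders}\label{S4}

Assume that $\dd^+\neq0$. We fix a nonzero measure $\lambda$, with $0\leq\lambda\leq\dd^+$, supported in a compact set $\Sigma\subset Q$ such that $|\Sigma|=0$ and $\dd^-(\Sigma)=0$. This is possible because sets of zero capacity are Lebesgue null. We work with the family
\[
\Z=(u-h,\ v-h,\ Z_3),\qquad\text{so that}\quad w=Z_1-Z_2.
\]
The admissible function $Z_3$ and a nonnegative function $\kappa_0\in L^1(Q)$ are arbitrary; they will be chosen later. With a large constant $C_0$, we put
\[
\kappa=\dd^-+\big(C_0|\mathbf f|+C_0\DD\one_{\{|w|\leq1\}}+\kappa_0\big)dxdt,\qquad\text{so that}\quad\kappa(\Sigma)=0.
\]
We fix a convex $\beta\in C^2(\mathbb{R})$ with $\beta=0$ on $(-\infty,0]$ and $\beta'=1$ on $[1,\infty)$. Then
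\begin{equation}\label{both}
\LL[\beta(\pm w)]\geq\lambda-\kappa.
\end{equation}

Our first lemma says that, where $|\Z|$ is of order $K$, little flux crosses the levels $w=\pm\delta K$. Let $\eta$ be smooth, $0\leq\eta\leq1$, equal to $1$ on $\{\frac14\leq|\mathbf z|\leq3\}$ and supported in $\{\frac18\leq|\mathbf z|\leq4\}$. Put $\eta_K=\eta(\Z/K)$ and $\beta_s(r)=s\beta(r/s-1)$.

\begin{lemma}\label{flat}
Let $0<\delta\leq1/2$, $s=\delta K\geq1$ and $G^\pm=(1-\eta_K)\beta(\pm w)+\eta_K\beta_s(\pm w)$. There is a function $\nn=\nn_{K,\delta}\geq0$ such that
\[
\LL[G^\pm]\geq\lambda-\kappa-\nn,\qquad\limsup_{K\to\infty}\int_Q\nn\leq C\delta^{1/p}.
\]
\end{lemma}

\begin{proof}
We treat the sign $+$. The function $\Psi=\beta-\beta_s$ satisfies $0\leq\Psi\leq2s$ and $0\leq\Psi'\leq\one_{[0,2s]}$. For $G=\eta_K\Psi(w)$, the chain rule gives
\begin{equation}\label{ee}
\LL[G]=\sum_iG_if_i-\eta_K\beta''(w)\DD+\eta_K\beta_s''(w)\DD-R.
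\end{equation}
Since $|\sigma|D+|\nabla w|D^{p-1}\leq C\DD^{1/p}D^{p-1}$, we have
\[
\int_Q|R|\leq C\int_{\{|\Z|\leq4K\}}\Big(\frac1K\one_{\{|w|\leq2s\}}\DD^{1/p}D^{p-1}+\frac{s}{K^2}D^p\Big)\leq C\delta^{1/p}.
\]
Moreover $\int_\Omega G(\Z(t))\leq2s\,|\{|\Z(t)|\geq K/8\}|\leq C\delta$. The first two terms on the right of (\ref{ee}) tend to $0$ in $L^1(Q)$ as $K\to\infty$, by dominated convergence. Integrating (\ref{ee}) we obtain $\limsup_K\int\eta_K\beta_s''(w)\DD\leq C\delta^{1/p}$. Now subtract (\ref{ee}) from (\ref{defect}) written for $\beta$, and take for $\nn$ the sum over both signs of $\eta_K\beta_s''(\pm w)\DD+|R|$.
\end{proof}

For $K\geq1$ and $z=(x_0,t_0)$ we set
\[
Q_r(z)=B_r(x_0)\times(t_0-K^{2-p}r^p,\ t_0+K^{2-p}r^p),\qquad\QQ_\rho=B_\rho\times(-\rho^p,\rho^p).
\]
We map $Q_r(z)$ onto $\QQ_1$ and denote the rescaled objects by a hat:
\[
\hat\Z(x,t)=K^{-1}\Z(x_0+rx,\ t_0+K^{2-p}r^pt).
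\]
Gradients, $b$ and $D$ are multiplied by $r/K$, fluxes by $(r/K)^{p-1}$, and $\DD$ by $(r/K)^p$. For a measure $\pi$ acting as a source, $\hat\pi$ is its image divided by $Kr^N$. The equations and the constants $\Lambda_1,\Lambda_2$ are preserved.

We fix $\gamma\in(0,p-2)$ so small that
\[
q_*:=p-1-\gamma+(1-\gamma)\frac pN>(1+\gamma)(p-1),\qquad(1-\gamma)p>p-1-\gamma.
\]
Note that $q_*<p_c$. The measure
\[
\mm=\Big(\frac1K\sum_i\frac{|\nabla Z_i|^p}{(1+|Z_i|/K)^{1+\gamma}}+b^p+|\mathbf f|+\frac{\DD\,\one_{\{|w|\leq K\}}}{K^{1/2}(1+|w|)^{1/2}}\Big)dxdt+\sum_i|\nu_i|
\]
has a mass bounded independently of $K$, as one sees by summing over dyadic levels. For any Borel set $E$ and $0<\delta\leq1$,
\begin{equation}\label{mh}
\int_E\Big(\sum_i\frac{|\nabla\hat Z_i|^p}{(1+|\hat Z_i|)^{1+\gamma}}+K\hat b^p\Big)\leq\hat\mm(E),\qquad\int_{E\cap\{|\hat w|\leq\delta\}}\hat\DD\leq\Big(\delta+\frac1K\Big)^{1/2}\hat\mm(E).
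\end{equation}
By H\"older's inequality,
\begin{equation}\label{hol}
\int_E\hat D^{p-1}\leq C\hat\mm(E)^{1/p'}\Big(\int_E(1+|\hat\Z|)^{(1+\gamma)(p-1)}\Big)^{1/p}.
\end{equation}

\begin{lemma}\label{osc}
Let $\EE=\hat\mm(\QQ_1)$, let $\cc$ be the mean of $\hat\Z$ on $\QQ_1$, and let $a^{q_*}$ be the mean of $|\hat\Z|^{q_*}$ on $\QQ_1$. Assume that $\EE\leq1$ and $a\leq4$. Then
\begin{equation}\label{o1}
\int_{\QQ_1}|\hat\Z-\cc|\leq C\EE^{1/p}.
\end{equation}
For any $\delta\in(0,1]$, if $\EE$ is small enough in terms of $\delta$, then
\begin{equation}\label{o2}
\int_{\QQ_{1/2}\cap\{|\hat\Z-\cc|>\delta\}}\big((1+|\hat\Z|)^{q_*}+\hat D^{p-1}\big)\leq C_\delta\,\EE^{1+\frac1{Np}}.
\end{equation}
\end{lemma}

\begin{proof}
We drop the hats. By (\ref{mh}) and H\"older's inequality, $\int_{\QQ_1}(D+D^{p-1})\leq C\EE^{1/p}$. By the equations, the mean of $\Z(\cdot,t)$ against a fixed cut-off function has total variation at most $C\EE^{1/p}$ in time. Poincar\'e's inequality on each slice then gives (\ref{o1}).

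Let $\Gamma(\mathbf z)=(1+|\mathbf z-\cc|^2)^{(1-\gamma)/2}-1$. It satisfies $\Gamma\leq|\mathbf z-\cc|$, $|\nabla\Gamma|\leq1$ and $|\nabla^2\Gamma|\leq C(1+|\mathbf z|)^{-1-\gamma}$. The chain rule holds for $\Gamma$, since the errors due to $\chi_n$ are $O(n^{-\gamma})$. Testing it with a cut-off function, we get
\begin{equation}\label{sup}
\mathop{\rm ess\,sup}_{|t|<2^{-p}}\int_{B_{1/2}}\Gamma(\Z(t))\leq C\int_{\QQ_1}\big(\Gamma(\Z)+D^{p-1}\big)+C\EE\leq C\EE^{1/p}.
\end{equation}
Put $\vartheta=(p-1-\gamma)/p$, $m=(1-\gamma)/\vartheta>1$ and $\phi=(|\Z-\cc|^\vartheta-(\delta/2)^\vartheta)^+$. Then $\phi^m\leq C_\delta\Gamma(\Z)$ and $\int_{\QQ_1}|\nabla\phi|^p\leq C_\delta\EE$. If $\EE$ is small, (\ref{sup}) shows that $\phi(\cdot,t)$ vanishes on half of $B_{1/2}$. So the Gagliardo--Nirenberg inequality gives
\[
\int_{\QQ_{1/2}}\phi^{p(1+m/N)}\leq C\int_{\QQ_{1/2}}|\nabla\phi|^p\ \Big(\mathop{\rm ess\,sup}_t\int_{B_{1/2}}\phi^m\Big)^{p/N}\leq C_\delta\EE^{1+1/N}.
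\]
Since $\vartheta p(1+m/N)=q_*$, this bounds the first term of (\ref{o2}). The second term is then bounded by (\ref{hol}).
\end{proof}

\begin{proposition}\label{heavy}
There exist $c_0>0$ and, for every large $K$, a point $z_K\in\Sigma$ and a radius $r_K\leq K^{-1/(2N)}$ with the following properties. After rescaling $Q_{r_K}(z_K)$, we have $\hat\lambda(\QQ_{1/4})\geq c_0$ and, for every $R\geq1$,
\[
\limsup_{K\to\infty}\Big(\hat\mm(\QQ_R)+\int_{\QQ_R}|\hat\Z|^{q_*}\Big)<\infty,\qquad\lim_{K\to\infty}\hat\kappa(\QQ_R)=0.
\]
\end{proposition}

\begin{proof}
\textit{Step 1. Choice of the point.} Let $r_0=K^{-1/(2N)}$, and let $\Sigma_K$ be the union of the cylinders $Q_{r_0}(z)$, $z\in\Sigma$. Then $\Sigma_K\subset Q$ for large $K$, and $\kappa(\Sigma_K)\to0$. For fixed $K$ the cylinders are the balls of a metric. By Vitali's covering lemma, for any finite measure $\pi\geq0$ and any $M>0$,
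\begin{equation}\label{vit}
\lambda\big\{z\in\Sigma:\ \pi(Q_r(z))>M\lambda(Q_{5r}(z))\text{ for some }r\leq r_0\big\}\leq\pi(\Sigma_K)/M.
\end{equation}
Let $\varepsilon_0=20^{-N-p-2}$. We choose $M$ large, $\delta$ small in Lemma \ref{flat}, and $\epsilon_K\to0$ slowly. By (\ref{vit}), for large $K$, at least half of the mass of $\lambda$ is carried by points $z$ such that, for all $r\leq r_0$,
\begin{equation}\label{good}
\mm(Q_r)\leq M\lambda(Q_{5r}),\qquad\nn(Q_r)\leq\varepsilon_0\lambda(Q_{5r}),\qquad\kappa(Q_r)\leq\epsilon_K\lambda(Q_{5r}).
\end{equation}
Here $M$ and $\delta$ do not depend on $K$. For fixed $K$ and $\lambda$-a.e. $z$ we also have
\begin{equation}\label{ae}
\inf_{r\leq r_0}\frac{\lambda(Q_{5r})}{r^{N+p}}>0,\qquad\lim_{r\to0}\frac1{\lambda(Q_{5r})}\int_{Q_r\cap\{|w|\leq20K\}}\DD=0.
\end{equation}
The first property follows from (\ref{vit}) for the Lebesgue measure. The second follows from (\ref{vit}) with $r_0$ replaced by arbitrarily small radii, since $|\Sigma|=0$. We fix $z=z_K$ satisfying (\ref{good}) and (\ref{ae}).

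\textit{Step 2. Passing from one scale to the next.} Let $r_j=20^{-j}r_0$ and $d_j=\lambda(Q_{5r_j})/(Kr_j^N)$. Let $\EE_j,\cc_j,a_j$ be the quantities of Lemma \ref{osc} for $Q_{r_j}$. Then $\EE_j\leq Md_j$ and, in the $j$-th rescaling, $d_{j+1}=20^N\hat\lambda(\QQ_{1/4})$.

As $K\to\infty$ we have $Kr_0^N\to\infty$, hence $d_0\to0$ and $\cc_0\to0$. By (\ref{lev}), $\int_{\{|\Z|>K\}}|\Z|^{q_*}\leq CK^{q_*-p_c}$, so that $a_0^{q_*}\leq1+C(Kr_0^N)^{-1-p/N}$.

Let $\varepsilon>0$ be small, depending on $M$ and $\delta$. We say that the index $j$ is \textit{light} if $d_j\leq\varepsilon$, $a_j\leq4$ and $|\cc_j|\leq2$. In that case Lemma \ref{osc} gives
\begin{equation}\label{step}
|\cc_{j+1}-\cc_j|\leq C(Md_j)^{1/p},\qquad a_{j+1}\leq|\cc_j|+1+C(M\varepsilon)^{1/q_*}\leq4.
\end{equation}
We claim that, for a light index $j$,
\begin{equation}\label{decay}
d_{j+1}\leq20^{-p-1}d_j\qquad\text{if }|\cc_j|\geq1/2,\text{ or if }j\text{ is large enough in terms of }K,z.
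\end{equation}

Suppose first that $|\cc_j|\geq1/2$. By symmetry we may assume that the first component of $\cc_j$ does not exceed the second. On the set $\{|\Z/K-\cc_j|<\delta/2\}$ we have $\eta_K=1$ and $w<\delta K$. So $G^+$ and its gradient vanish there. Everywhere, $|G^+|\leq C|\Z|$ and $|\nabla G^+|\leq C$. We test Lemma \ref{flat} with a cut-off function equal to $1$ on $\QQ_{1/4}$ and supported in $\QQ_{1/2}$. By (\ref{o2}) with $\delta/4$, and (\ref{good}),
\[
20^{-N}d_{j+1}\leq(\epsilon_K+\varepsilon_0)d_j+C_\delta(Md_j)^{1+\frac1{Np}}\leq3\varepsilon_0d_j.
\]

For the second case we use $\beta_{10K}(w)$ instead of $G^+$. This function vanishes where $|\Z/K-\cc_j|\leq1$, and $\LL[\beta_{10K}(w)]\geq\lambda-\kappa-C\DD\one_{\{|w|\leq20K\}}$. By (\ref{ae}), the last term contributes at most $\varepsilon_0d_j$ when $j$ is large. This proves (\ref{decay}).

\textit{Step 3. Stopping.} By (\ref{ae}) we have $d_j\geq c\,20^{-pj}$ for all $j$. Hence the inequality in (\ref{decay}) cannot hold for all large $j$. By (\ref{step}), there is therefore a first index $j\geq1$ such that $d_j>\varepsilon$ or $|\cc_j|>1$. All the previous indices are light.

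Suppose that $d_j\leq\varepsilon$. Then $1<|\cc_j|\leq1+C(M\varepsilon)^{1/p}$. By induction, (\ref{step}) and (\ref{decay}) show that, for all $i\geq0$, the index $j+i$ is light, $|\cc_{j+i}|\geq1/2$, and $d_{j+i}\leq20^{-(p+1)i}\varepsilon$. This is impossible.

Thus $d_j>\varepsilon$. We take $r_K=r_{j-1}$ and $c_0=20^{-N}\varepsilon$. Since $d_j\leq20^{Nj}d_0$, the index $j$ tends to infinity with $K$. The bounds on $\QQ_R$ then follow from (\ref{good}) and the lightness of the previous indices.
\end{proof}

By (\ref{hol}), in these cylinders $\hat D^{p-1}$ is bounded in $L^1(\QQ_R)$ for every $R$, and
\begin{equation}\label{equi}
\int_E\hat D^{p-1}\leq C|E|^\alpha\qquad\text{for }E\subset\QQ_1.
\end{equation}

\begin{proof}[Proof of Theorem \ref{T2}]
Suppose that $u\neq v$, so that $\dd^+\neq0$ by Lemma \ref{def}. Since $\dd^+\leq C|\mu_s|$, we can choose $\lambda$ and $\Sigma$ such that $\lambda(B_r(x)\times(t-r^p,t+r^p))\leq Cr^N$ for all $(x,t)\in\Sigma$ and all $r\leq r_*$, with $r_*>0$. We apply Proposition \ref{heavy} with $Z_3=\kappa_0=0$. Since $K^{2-p}\leq1$, it gives $c_0Kr_K^N\leq Cr_K^N$, which is false for large $K$.
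\end{proof}

\section{Homogeneous operators}\label{S5}

In this section $A$ is homogeneous and we prove Theorem \ref{T1}. Suppose that $u\neq v$, so that $\dd^+\neq0$. By (\ref{time}), either $\dd^+\ll\omega\otimes dt$, or $\dd^+$ charges a slice $\Omega\times\{t_0\}$. We exclude these two cases in turn.

Below, $Z$ denotes any of the functions $\pm Z_1,\pm Z_2$, and $F$ is its flux. Since $A$ is odd, $|F-A(\nabla Z)|\leq C(|\nabla Z|+b)^{p-2}b$. By (\ref{A1}) and Young's inequality, for any vector $\zeta$,
\begin{equation}\label{mon}
(F-A(\zeta)).(\nabla Z-\zeta)\geq c|\nabla Z-\zeta|^p-C(|\zeta|^{p-1}b+b^p).
\end{equation}

Let $\bar v\geq0$ be admissible, with flux $A(\nabla\bar v)$. By (\ref{lev}) and H\"older's inequality,
\begin{equation}\label{sum}
(1+\bar v)^{-1-\epsilon}|\nabla\bar v|^p\in L^1(Q),\qquad(1+\bar v)^{-\frac1{p'}-\epsilon}|\nabla\bar v|^{p-1}b\in L^1(Q)\qquad\forall\epsilon>0.
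\end{equation}
Let $G\geq0$ be a $C^2$ function of the pair $(Z,\bar v)$, with bounded gradient and $G(0)=0$, $\nabla G(0)=0$. We apply (\ref{chain}) to $G\chi_n$, where $\chi_n$ refers to this pair, and integrate. By (\ref{lev}),
\begin{equation}\label{hess}
\sup_n\int_Q\chi_n\HH[G]<\infty.
\end{equation}

\subsection{The absolutely continuous case}

Assume that $\dd^+\ll\omega\otimes dt$. If a measure on $\Omega$ does not charge the sets of zero elliptic $p$-capacity, its product with $dt$ is diffuse \cite[Theorem 2.16]{DPP}. So we may assume that $\omega$ is carried by a set of zero elliptic capacity. After multiplying $\omega$ by a constant, we may choose $\lambda\leq\omega\otimes dt$.

By \cite{DMOP} there is a renormalized solution $\bar v=\bar v(x)\geq0$ of $-\mathcal{A}(\bar v)=\omega$ in $\Omega$, with zero boundary values. It satisfies
\begin{equation}\label{ell}
\int_\Omega A(\nabla\bar v).\nabla\varphi=0
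\end{equation}
for every $\varphi\in W_0^{1,p}(\Omega)\cap L^\infty(\Omega)$ which vanishes on some set $\{\bar v>k\}$. As a function on $Q$ it is admissible. It has an $A$-superharmonic representative, so by \cite{KiMa}, when $B_{13r}\subset\Omega$,
\begin{equation}\label{km}
\bar v\geq c\big(r^{p-N}\omega(B_r)\big)^{1/(p-1)}\quad\text{a.e. in }B_r.
\end{equation}
We put $V=1+\bar v$.

\begin{lemma}\label{ratio}
For every $R>0$ we have $V^{p-1}|\nabla T_R(Z/V)|^p\in L^1(Q)$.
\end{lemma}

\begin{proof}
Let $s=Z/V$. Let $\Phi$ be smooth, even and convex, with $\Phi(0)=0$, $\Phi''$ compactly supported and $\Phi''=1$ on $[-R,R]$. For $G=V\Phi(s)$ we have
\[
\HH[G]=\Phi''(s)\big(F-sA(\nabla\bar v)\big).\nabla s.
\]
For a.e. $t$ we use in (\ref{ell}) the test function $\chi_n\int_0^s\Phi''(r)(r-|r|^{p-2}r)\,dr$. The term containing $\nabla\chi_n$ has a bounded integral over $Q$, by (\ref{lev}). We add the result to (\ref{hess}). By homogeneity,
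\[
\sup_n\int_Q\chi_n\Phi''(s)\big(F-A(s\nabla\bar v)\big).\nabla s<\infty.
\]
Since $V\nabla s=\nabla Z-s\nabla\bar v$, the lemma follows from (\ref{mon}) with $\zeta=s\nabla\bar v$, and (\ref{sum}).
\end{proof}

We apply Proposition \ref{heavy} with $Z_3=\bar v$. We choose $\kappa_0$ so that it dominates a positive multiple of each function of Lemma \ref{ratio}, for $R\in\mathbb{N}$.

From $c_0Kr_K^N\leq2\omega(B_{r_K})K^{2-p}r_K^p$ and (\ref{km}), we get $\hat V\geq c$ in $\QQ_1$. Since $\hat\kappa(\QQ_1)\to0$, it follows that $\nabla T_R(\hat Z_i/\hat V)\to0$ in $L^p(\QQ_1)$, for $i=1,2$ and every $R$. The quotients $\hat Z_i/\hat V$ are bounded in $L^{q_*}(\QQ_1)$. By Poincar\'e's inequality, $\hat w/\hat V-s_K(t)\to0$ in $L^1(\QQ_1)$ for suitable functions $s_K$ of $t$ alone.

At each time, one of the two functions $\hat w^\pm$ is bounded on $B_1$ by $\min(|\hat w|,\hat V|\hat w/\hat V-s_K|)$. This bound tends to $0$ in measure and is bounded in $L^{q_*}$, so it tends to $0$ in $L^1(\QQ_1)$. Fix $\xi\in C_c^1(B_1)$ with $\xi\geq0$ and $\xi=1$ on $B_{1/4}$, and set
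\[
m_\pm(t)=\int_{B_1}\xi\,K^{-1}\beta(\pm K\hat w)\,dx,\qquad m=\min(m_+,m_-).
\]
We have shown that $m\to0$ in $L^1(-1,1)$.

Let $\iota(t)=\pm1$ be a sign which realizes the minimum. By (\ref{both}), as measures in $t$,
\[
m_\pm'\geq\int_{B_1}\xi\,d(\hat\lambda-\hat\kappa)-\int_{\{\pm\hat w>0\}}|\hat\sigma||\nabla\xi|\,dx.
\]
The first term on the right is the same for both signs. If we subtract its primitive from $m_\pm$, we obtain two $BV$ functions whose derivatives have nonnegative singular parts. Their minimum has the same property, and at a.e. point its derivative is that of a function realizing the minimum. So the inequality holds for $m$, with the sign $\iota(t)$. Testing it with a cut-off function in time, we get
\begin{equation}\label{min}
c_0\leq C\int_{-1}^1m\,dt+C\hat\kappa(\QQ_1)+C\int_{\QQ_1\cap\{\xi>0,\ \iota\hat w>0\}}|\hat\sigma|.
\end{equation}

Fix $\delta>0$. Since $m\to0$ in $L^1$, the set $\{\xi>0,\ \iota\hat w>\delta\}$ has measure tending to $0$. Its contribution to (\ref{min}) tends to $0$ by (\ref{equi}). On the remaining set we use $|\hat\sigma|\leq C\hat\DD^{1/p}\hat D^{p-2}$, together with $(p-2)p'<p-1$ and (\ref{mh}). Letting $K\to\infty$ we obtain $c_0\leq C\delta^{1/(2p)}$, a contradiction for small $\delta$.

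\subsection{The atomic case}

Now assume that $\dd^+$ charges $\Omega\times\{t_0\}$, and choose $\Sigma$ inside this slice. Note that $\lambda$ is singular.\medskip

\textit{Step 1. The comparison solutions.} We solve (\ref{pmu}) for all $t>0$, with zero initial value and with nonnegative smooth data which are supported in $\{t_0-1/n<t<t_0\}$ and tend narrowly to $\lambda$. By Theorem \ref{sta} we obtain in the limit an R-solution $\bar v\geq0$ with datum $\lambda$. It vanishes for $t<t_0$. For $t>t_0$ it is a weak solution of $\bar v_t=\mathcal{A}(\bar v)$, bounded away from $t=t_0$. For $\ell>0$ we set
\[
\bar v_\ell(x,t)=\ell\,\bar v\big(x,\ t_0+\ell^{p-2}(t-t_0)\big)\quad\text{for }t>t_0,
\]
and $\bar v_\ell=0$ for $t\leq t_0$. By homogeneity, $\bar v_\ell$ is an R-solution with datum $\ell\lambda$. The comparison principle, applied to the approximating solutions as in \cite{BeCr}, shows that $\bar v_\ell$ is nondecreasing in $\ell$. Equivalently, $(t-t_0)^{1/(p-2)}\bar v$ is nondecreasing in $t$.\medskip

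\textit{Step 2. A global estimate.} Fix $\ell$, $Z$ and a sign $\pm$. Put $\theta=1/(2p)$, $V=1+\bar v_\ell$, $\rho=V^{1-\theta}$, and write $\rho',\rho''$ for the derivatives of $\rho$ with respect to $V$. Set
\[
s=\pm\frac{Z-\bar v_\ell}{\rho},\qquad W=\rho\,\beta(s),\qquad P=\nabla Z-\nabla\bar v_\ell,\qquad\bar F=A(\nabla\bar v_\ell).
\]
Viewing $W$ as a function of $(Z,\bar v_\ell)$, we have
\[
\HH[W]=\frac{\beta''(s)}{\rho}\big(\pm(F-\bar F)-s\rho'\bar F\big).\big(\pm P-s\rho'\nabla\bar v_\ell\big)+\big(\beta(s)-s\beta'(s)\big)\rho''\,\bar F.\nabla\bar v_\ell.
\]
Here $\beta(s)-s\beta'(s)$ is bounded, $0\leq\rho'\leq1$, and $|s|\leq1$ on the support of $\beta''$. By Young's inequality, for any $\epsilon>0$, the cross terms satisfy
\[
\rho'|F-\bar F||\nabla\bar v_\ell|+\rho'|\bar F||P|\leq\epsilon|P|^p+C_\epsilon\big(b^p+(\rho')^{p'}|\nabla\bar v_\ell|^p\big).
\]
Using (\ref{mon}) with $\zeta=\nabla\bar v_\ell$, we obtain
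\[
\HH[W]\geq-C\big(V^{-1-\theta(p'-1)}|\nabla\bar v_\ell|^p+V^{\theta-1}|\nabla\bar v_\ell|^{p-1}b+b^p\big).
\]
The right-hand side is integrable by (\ref{sum}). Hence $\HH[W]\in L^1(Q)$, by (\ref{hess}).

We apply Proposition \ref{heavy} with $Z_3=\bar v$. We choose $\kappa_0$ so that it dominates a positive multiple of each of the functions $|\HH[W]|$ and $V^{-1-\theta}|\nabla\bar v_\ell|^p$, for all rational $\ell$, all $Z$ and both signs.\medskip

\textit{Step 3. Blow-up.} In the rescaled variables the slice becomes $\{t=0\}$. The gradient of $\hat\Z$ is locally bounded in $L^{p-1}$, and its time derivative is the sum of the divergence of a locally $L^1$-bounded field and of a locally bounded measure. By \cite{Si}, along a subsequence,
\[
\hat\Z\to(Y_1,Y_2,y)\quad\text{in }L^1_{loc}(\mathbb{R}^{N+1}),
\]
and the limit lies in $L^{q_*}_{loc}$. Let $\xi\in C_c^1(B_{1/2})$, $0\leq\xi\leq1$, $\xi=1$ on $B_{1/4}$. We integrate (\ref{both}) and the equation of $\bar v$ across $t=0$, and use (\ref{equi}). For a.e. $t\in(0,1)$ we get
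\begin{equation}\label{mass}
\int\xi\,(Y_1-Y_2)^\pm(t)\geq c_0-Ct^\alpha,\qquad\int\xi\,\hat Z_3(t)\geq c_0-Ct^\alpha.
\end{equation}

We need two known estimates for the nonnegative solution $\hat Z_3$ in $\{t>0\}$. The first is the local bound \cite[Chapter V, Theorem 4.1]{DiB}: for any $r>0$,
\[
\hat Z_3(x,t)\leq Cr^{-N-p}\int_{B_r(x)\times(t/2,t)}\hat Z_3^{\,p-1}+C(r^p/t)^{1/(p-2)}.
\]
It shows that $\hat Z_3$ is bounded on compact subsets of $\{t>0\}$, uniformly in $K$. Taking $r$ small, it also shows that the function
\[
\Theta(x,t)=t^{1/(p-2)}y(x,t),
\]
which is nondecreasing in $t$, tends to $0$ uniformly on $B_1$ as $t\to0$.

The second is the weak Harnack inequality \cite[Theorem 1.1]{Ku}. If $\mathsf a>0$ is the mean of $\hat Z_3(t_1)$ on $B_{1/2}$, then $\hat Z_3\geq c\,\mathsf a$ on $B_1\times(t_1+T_1/2,t_1+T_1)$, where $T_1=C\mathsf a^{2-p}$. By (\ref{mass}) we can fix a small $t_1$ for which $\mathsf a\geq c$. Hence there are $0<t_-<t_+$ and $c_1>0$ such that, a.e. in $B_1$,
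\begin{equation}\label{nondeg}
\Theta(\cdot,t)\leq c_1\quad\text{for }t\leq t_-,\qquad\Theta(\cdot,t)\geq2c_1\quad\text{for }t\geq t_+.
\end{equation}
The rescalings of $\bar v_\ell$ converge to $y_\ell=t^{-1/(p-2)}\Theta(x,\ell^{p-2}t)$. Let $Y$ be any of $\pm Y_1,\pm Y_2$, and put $w_\ell=Y-y_\ell$.\medskip

\textit{Step 4. A logarithmic estimate.} We claim the following, for every $\ell>0$.
\begin{enumerate}
\item[(a)] The functions $\one_{\{w_\ell>0\}}$ and $\one_{\{w_\ell<0\}}$ are nondecreasing in $t$ on $B_1\times(0,\infty)$.
\item[(b)] For any compact interval $I\subset(0,\infty)$, and locally uniformly in $\ell$,
\[
\int_{(B_1\times I)\cap\{|w_\ell|\leq k\}}|\nabla w_\ell|^p\leq
\begin{cases}Ck^2\log(2/k)&\text{if }0<k\leq1,\\ Ck^{1+\gamma}&\text{if }k\geq1.\end{cases}
\]
\end{enumerate}
The case $k\geq1$ follows from (\ref{mh}), since $y_\ell$ is locally bounded. For the rest it is enough to consider rational $\ell$. Indeed $\ell\mapsto y_\ell$ is monotone and continuous in $L^1_{loc}$, so (a) extends by taking unions and (b) by lower semicontinuity.

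We rescale the objects of Step 2 and drop the hats; $\rho'$ keeps its original values. Let $0\leq\varphi\in C_c^1(B_2\times(0,\infty))$ and
\[
\sigma_\ell=A(\nabla Z)-\bar F,\quad\DD_\ell=\sigma_\ell.P,\quad D_\ell=|\nabla Z|+|\nabla\bar v_\ell|+b,\quad\mathfrak b=b+\rho'|\nabla\bar v_\ell|.
\]
On the support of $\varphi$, $\bar v_\ell$ is bounded and $\rho=O(K^{-\theta})$. Thus $W\to(\pm w_\ell)^+$ in $L^1$. Moreover $\mathfrak b\to0$ in $L^p$ there. For $b$ this follows from (\ref{mh}). For the other term it follows from the choice of $\kappa_0$ because, in the original variables, $K^{-1}(\rho')^p\leq CV^{-1-\theta}$ where $V\leq CK$.

The gradient of $W$ and its flux $F_W$ vanish where $s\leq0$, and
\[
|\nabla W\mp\beta'(s)P|\leq C\mathfrak b,\qquad|F_W\mp\beta'(s)\sigma_\ell|\leq CD_\ell^{p-2}\mathfrak b.
\]
Therefore $F_W.\nabla W\geq\beta'(s)^2\DD_\ell-CD_\ell^{p-1}\mathfrak b\,\one_{\{s>0\}}$.

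Let $0<\delta\leq1$. The chain rule holds for $\log(1+W/\delta)$ on the support of $\varphi$, since the errors due to $\chi_n$ are $O(n^{-1}\log n)$. It gives
\[
\LL[\log(1+W/\delta)]\geq\frac{F_W.\nabla W}{(W+\delta)^2}-\frac{|f|+|\HH[W]|}{\delta}.
\]
We test this with $\varphi^2$. The last term tends to $0$ as $K\to\infty$, because $\hat\kappa\to0$. So do the terms containing $\mathfrak b$, by H\"older's inequality and (\ref{mh}), since $1+|Z|\leq C(1+W)$ where $s>0$. Hence
\[
\int\varphi^2\frac{\beta'(s)^2\DD_\ell}{(W+\delta)^2}\leq-\int(\varphi^2)_t\log\Big(1+\frac W\delta\Big)+2\int\varphi|\nabla\varphi|\frac{\beta'(s)|\sigma_\ell|}{W+\delta}+o(1).
\]
By (\ref{A2}), $|\sigma_\ell|^2\leq CD_\ell^{p-2}\DD_\ell$. So the second integral on the right is at most half of the left-hand side, plus $C\int D_\ell^{p-2}|\nabla\varphi|^2\leq C_\varphi$. Also $|\nabla W|^p\leq C\beta'(s)^2\DD_\ell+C\mathfrak b^p$. Letting $K\to\infty$ we obtain, with $W_\infty=(\pm w_\ell)^+$,
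\[
c\int\varphi^2\frac{|\nabla W_\infty|^p}{(W_\infty+\delta)^2}\leq-\int(\varphi^2)_t\log\Big(1+\frac{W_\infty}\delta\Big)+C_\varphi,
\]
where $C_\varphi$ is locally uniform in $\ell$. Taking $\delta=k$ gives (b). Dividing by $\log(1/\delta)$ and letting $\delta\to0$ gives $\int(\varphi^2)_t\one_{\{\pm w_\ell>0\}}\leq0$, which is (a).\medskip

\textit{Step 5. For a.e. $\ell$, the function $w_\ell$ has a constant sign on $B_1\times(0,\infty)$.} Let $J\subset(0,\infty)$ be a compact interval. Let $I=[t_1,t_2]$ be any interval such that $\ell^{p-2}t_1\leq t_-$ and $\ell^{p-2}t_2\geq t_+$ for all $\ell\in J$. We set
\[
H_\ell(x)=\int_Iw_\ell(x,t)\,t^{\frac1{p-2}}\,\frac{dt}t,\qquad E_\ell=\{x\in B_1:|H_\ell(x)|<\epsilon\}.
\]
Then $H_\ell\in W^{1,1}(B_1)$. By (\ref{nondeg}),
\[
\partial_\ell H_\ell=-\frac{p-2}\ell\big(\Theta(x,\ell^{p-2}t_2)-\Theta(x,\ell^{p-2}t_1)\big)\leq-c,
\]
and therefore
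\begin{equation}\label{av}
\int_J|E_\ell|\,d\ell\leq C\epsilon.
\end{equation}

By (a), for a.e. $x$ the function $w_\ell(x,\cdot)$ does not take both signs. Hence $\int_{E_\ell\times I}|w_\ell|\leq C\epsilon|E_\ell|$. We split $E_\ell\times I$ into the set where $|w_\ell|\leq\epsilon$ and the sets where $k/2<|w_\ell|\leq k$, for $k=2^i\epsilon$, $i\geq1$. Each of the latter has measure at most $C\epsilon|E_\ell|/k$. We apply H\"older's inequality and (b) on each set. The sum over $k\geq1$ converges because $1+\gamma<p-1$. We obtain, for small $\epsilon$,
\[
\int_{E_\ell}|\nabla H_\ell|\leq C\int_{E_\ell\times I}|\nabla w_\ell|\leq C\log^2(1/\epsilon)\big(\epsilon^{2/p}+\epsilon^{1/p'}\big)|E_\ell|^{1/p'}.
\]
Now we use Poincar\'e's inequality for $T_\epsilon(H_\ell)$, then Jensen's inequality and (\ref{av}):
\[
\int_J\min\big(|\{H_\ell\geq\epsilon\}|,\ |\{H_\ell\leq-\epsilon\}|\big)\,d\ell\leq C\log^2(1/\epsilon)\big(\epsilon^{1/p}+\epsilon^{1-2/p}\big).
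\]
The right-hand side tends to $0$ with $\epsilon$. Thus, for a.e. $\ell\in J$, $H_\ell$ has a constant sign on $B_1$. By (a), so has $w_\ell$ on $B_1\times I$. Since $J$ and $I$ can be taken arbitrarily large, the claim follows.\medskip

\textit{Step 6. Conclusion.} Put $y_0=0$ and $y_{-\ell}=-y_\ell$. On $B_1\times(0,\infty)$, the family $(y_\ell)_{\ell\in\mathbb{R}}$ is nondecreasing and continuous in $L^1_{loc}$. By Step 5, for a.e. $\ell$, either $Y_i\geq y_\ell$ or $Y_i\leq y_\ell$ there. By (\ref{nondeg}), $\sup_\ell y_\ell\geq2c_1t^{-1/(p-2)}$, which is not in $L^{q_*}$ near $t=0$. So $Y_i$ lies neither above nor below the whole family. It follows that $Y_i=y_{\ell_i}$ for some $\ell_i\in\mathbb{R}$, $i=1,2$. Then $Y_1-Y_2$ has a constant sign on $B_1\times(0,\infty)$, which contradicts (\ref{mass}). This ends the proof of Theorem \ref{T1}.

\section{Absorption terms and a counterexample}

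\subsection{The contraction property}

\begin{lemma}\label{kato}
Let $\mu,\tilde\mu\in\mathcal{M}_b(Q)$ and $\phi,\tilde\phi\in L^1(Q)$. Assume that (\ref{pmu}) has only one R-solution $u$ with data $(\mu+\phi,u_0)$, and only one R-solution $v$ with data $(\tilde\mu+\tilde\phi,v_0)$. Let $\Psi\in C^2(\mathbb{R})$ be convex, with $\Psi=0$ on $(-\infty,0]$, $\Psi'\leq1$ and $\Psi''$ bounded. Then, with $w$ and $\DD$ as above, for a.e. $t$,
\[
\int_\Omega\Psi(w(t))+\int_0^t\!\!\int_\Omega\Psi''(w)\DD\leq\int_\Omega\Psi(u_0-v_0)+\int_0^t\!\!\int_\Omega\Psi'(w)(\phi-\tilde\phi)+(\mu-\tilde\mu)^+(Q).
\]
\end{lemma}

\begin{proof}
Write $\mu^\pm=m_\pm+\pi_\pm$ and $\tilde\mu^\pm=m_\pm+\tilde\pi_\pm$, where $m_\pm=\inf(\mu^\pm,\tilde\mu^\pm)$. Then $\pi_++\tilde\pi_-=(\mu-\tilde\mu)^+$. We approximate these six measures as in Theorem \ref{sta}. The negative parts of the approximations tend to $0$ in $L^1(Q)$. Hence the resulting $\mu_n,\tilde\mu_n$ satisfy
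\[
\limsup_{n\to\infty}\|(\mu_n-\tilde\mu_n)^+\|_1\leq(\mu-\tilde\mu)^+(Q).
\]
For the corresponding solutions $u_n,v_n$, the inequality follows by testing with $\Psi'(u_n-v_n)$. By Theorem \ref{sta} and the uniqueness assumption, along a subsequence $u_n\to u$ and $v_n\to v$ a.e., together with their gradients. We conclude by Fatou's lemma and dominated convergence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Adding an integrable function does not change the singular part of a measure. So Lemma \ref{kato} applies with $\phi=-\mathcal{G}(u)$ and $\tilde\phi=-\mathcal{G}(v)$. We let $\Psi'$ increase to $\one_{(0,\infty)}$ and use the monotonicity of $\mathcal{G}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C}]
The measure $\mu+u_0\otimes\delta_0$ satisfies (\ref{time}) on $\Omega\times(-1,T)$. So (i) follows from Theorem \ref{T3}, Theorem \ref{sta} and \cite[Theorem 2.1]{BN2}. The first assertion of (ii) is also a case of Theorem \ref{T3}. In \cite[Theorem 2.5]{BN2} it is assumed that $|\mu_s|\leq\omega\otimes F$, with $\omega(B_r)\leq Cr^{N-p}$ for small $r$. Then (\ref{dens}) holds whenever $t$ is a Lebesgue point of $F$, and Theorem \ref{T3} applies again.
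\end{proof}

\subsection{A non homogeneous operator}

The example below is reminiscent of Serrin's \cite{Se}, in that the operator conducts poorly in the angular directions.\medskip

\begin{proof}[Proof of Theorem \ref{T4}]
Write $x=r\theta$ with $|\theta|=1$, and let $\alpha=(N-p)/(p-1)$. For a small $\epsilon>0$ we set
\[
\psi(\theta)=\epsilon|\theta_1|^{2/(p-2)}\theta_1,\qquad v=r^{-\alpha}-1,\qquad u=(1+\psi)^{1/(p-1)}v.
\]

\textit{The operator.} Fix $x$ with $\theta_1\neq0$. Put $e=-\theta$ and decompose vectors as $\xi=\xi_ee+\xi^\perp$. We have $\nabla v=|\nabla v|e$ and $\nabla u=|\nabla v|(e+y)$, where
\[
(1+y_e)^{p-1}=1+\psi,\qquad0<|y_e|\leq\tfrac14,\qquad|y^\perp|^p\leq C\epsilon^{p-2}y_e^2.
\]
With $k=|y^\perp|^{p-2}\leq1/2$, we define
\[
B_0(\xi)=(1-k)|\xi_e|^{p-2}\xi_ee+|\xi^\perp|^{p-2}\xi^\perp+k|\xi|^{p-2}\xi.
\]
This map satisfies (\ref{A1}) and (\ref{A2}) with constants independent of $x$, and $B_0(e)=e$. The vector $E=B_0(e+y)-(1+\psi)e$ satisfies
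\[
|E|\leq Ck|y^\perp|\leq C\epsilon^{(p-2)/2}\sqrt k\,|y_e|.
\]
We correct $B_0$ by setting
\[
B(\xi)=B_0(\xi)-\Big(1-\frac{|\xi_e-1-y_e|}{|y_e|}\Big)^+E.
\]
Then $B(0)=0$, $B(e)=e$ and $B(e+y)=(1+\psi)e$.

The correction has Lipschitz constant $|E|/|y_e|$ in the variable $\xi_e$, and it vanishes unless $\xi_e\in[\frac12,\frac32]$. If $\xi_e$ or $\zeta_e$ lies in this interval, then $|\xi|+|\zeta|\geq1/2$ and
\[
(B_0(\xi)-B_0(\zeta)).(\xi-\zeta)\geq c\big(|\xi_e-\zeta_e|^2+k|\xi-\zeta|^2\big)\geq2c\sqrt k\,|\xi_e-\zeta_e||\xi-\zeta|.
\]
Thus, for small $\epsilon$, the correction changes the left-hand side by at most one half, and the square of its increment is at most $C|\xi_e-\zeta_e|^2$. So $B$ satisfies (\ref{A1}) and (\ref{A2}). The same is true of $A(x,\xi)=|\nabla v|^{p-1}B(\xi/|\nabla v|)$.

\textit{The solutions.} By construction,
\[
A(x,\nabla v)=\alpha^{p-1}r^{1-N}e,\qquad A(x,\nabla u)=(1+\psi)\,\alpha^{p-1}r^{1-N}e.
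\]
Since $\psi$ is odd, integration along rays shows that $u$ and $v$ satisfy (\ref{ren}) and (\ref{flux}) with $f=g=h=0$ and $\mu=a\,\delta_0\otimes dt$, where $a=\alpha^{p-1}|S^{N-1}|$. This measure is singular because $p<N$. Hence $u$ and $v$ are stationary R-solutions of (\ref{pmu}), with initial values $u$ and $v$.

Suppose that each of them is the only R-solution for its initial value. We apply Lemma \ref{kato} with $\Psi=\beta(\cdot-j)$, $j\in\mathbb{N}$. Integrating along rays again, we get
\[
T\alpha^{p-1}\int_{S^{N-1}}\psi^+\,d\theta=\int_Q\Psi''(u-v)\,\DD\leq\int_\Omega(u-v-j)^+.
\]
This is false for large $j$.
\end{proof}

\end{document}
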